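# Reid's conjectures on surfaces with K² < 4χ

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $S$ be a minimal complex surface of general type with $K^2<4\chi$. We prove that the topological fundamental group of $S$ is finite or has a subgroup of finite index isomorphic to the fundamental group of a curve. We also prove that if $K^2<\frac{4g}{g+1}(\chi-g-2)$ and $\chi$ is large, then $S$ has a fibration of genus at most $g$. This settles two conjectures of Reid, the second with optimal slopes.

## 1. Introduction

Throughout, $S$ is a smooth minimal complex projective surface of general type. We write $K=K_S$, $\chi=\chi(\mathcal O_S)$ and $p_g=h^0(K)$. A *fibration of genus $h$* is a morphism onto a smooth curve whose general fibre is connected of genus $h$.

Reid made the following conjectures.

**Conjecture I** ([R1, Conjecture 4], [BHPV, p. 294]). If $K^2<4\chi$, then $\pi_1(S)$ is finite or commensurable with the fundamental group of a curve.

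**Conjecture II** ([R2, (0.0)]). There are rational numbers $a_2<a_3<\cdots$ tending to $4$, and rational numbers $b_g$, such that $K^2\le a_g\chi-b_g$ forces $S$ to have a pencil of curves of genus at most $g$.

### Previous results

Conjecture I was first posed for the algebraic fundamental group. In that form it is known in two cases:

- $K^2<3\chi$, by Reid [R1] and Horikawa [Ho].
- $S$ has an irregular finite étale cover. This follows from work of Xiao [X1] and Pardini's proof [Pa] of the Severi inequality $K^2\ge4\chi$ for surfaces of maximal Albanese dimension.

Mendes Lopes and Pardini [MP] record the remaining case as open, even on the line $K^2=3\chi$. The topological form is stated as a conjecture in the 2026 paper [FL]. It does not follow formally from the algebraic form, since Hu and Wu [HW] construct surfaces with infinite fundamental group and no nontrivial finite étale cover.

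For Conjecture II, the classical results concern the range $K^2<3p_g-7$; see [R2]. Xiao [X2] proved it with $a_g=4g/(g+1)$ for surfaces already known to have a hyperelliptic pencil. Konno [Kon] proved a related conjecture of Reid, on quadrics through the canonical image, for regular even surfaces. We do not address the conjecture on quadrics.

### New results

**Theorem A.** If $K^2<4\chi$, then the topological fundamental group $\pi_1(S)$ is finite, or has a subgroup of finite index isomorphic to $\pi_1(C)$ for a smooth projective curve $C$ of positive genus.

**Theorem B.** Let $g\ge2$. If
$$\chi\ge256(g+1)^4\qquad\text{and}\qquad K^2<\frac{4g}{g+1}(\chi-g-2),$$
then $S$ has a fibration of genus at most $g$. In particular, Conjecture II holds with $a_g=4g/(g+1)$ and $b_g=1024(g+1)^4$.

The bounds on $K^2$ in both theorems are sharp. The theorems follow from two inequalities.

**Theorem C.** Suppose $p_g>0$. Let $\mu$ be the largest multiplicity of a canonical divisor at a general point of $S$. Then
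$$K^2\ge4\chi-4\sqrt{2p_g}\,\bigl(2+\sqrt{\mu+1}\bigr).$$

**Theorem D.** Suppose $S$ has a connected unramified Galois cover $X\to S$ of infinite degree, and some point $x_0\in X$ lies on no compact curve. Then $K^2\ge4\chi$.

Theorem D extends the Severi inequality from surfaces of maximal Albanese dimension to all surfaces with generically large fundamental group.

### Method and credits

The strategy is that of Barja [Ba, Theorems 2.4 and 3.3]. He first proves a slope inequality whose error is negligible for large invariants, unless there is a special pencil. He then removes the error by passing to étale covers, which enlarge the invariants and preserve the slope. Covering arguments of this kind also occur in [R1], [X1] and [Pa].

Here Theorem C is the inequality with an error term, and Theorem D is its limit over covers. Since finite covers may not exist, we take the limit on $X$ itself, using von Neumann dimension.

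The new point is that $4\chi-K^2$ is bounded by the normalized dimension of the kernel of the total Koszul differential of $H^0(K)$, and that a degeneration shows this kernel to be small. We use Green's vanishing theorem [Gr]. The degeneration borrows from tensor rank theory, namely Koszul flattenings [LO] and Strassen's quadratic weights [St]. The Euler characteristic we compute is an analogue of the Charney–Davis quantity studied in [DO].

Sections 2 and 3 prove Theorems B and C and use no operator algebras. Sections 4–6 prove Theorem D, and Section 7 proves Theorem A.

## 2. The kernel of the Koszul differential

Let $\beta:W\times B\to R$ be a bilinear map, with $W$ and $B$ finite-dimensional. Write $\bigwedge W$ for the full exterior algebra. Define $D_\beta:\bigwedge W\otimes B\to\bigwedge W\otimes R$ by
$$D_\beta(w_1\wedge\dots\wedge w_p\otimes b)=\sum_j(-1)^{j-1}\,w_1\wedge\dots\widehat{w_j}\dots\wedge w_p\otimes\beta(w_j,b),$$
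and put
$$z(\beta)=2^{-\dim W}\dim\ker D_\beta .$$

This number is invariant under linear automorphisms of $W$, $B$ and $R$, and is upper semicontinuous in $\beta$. It does not change if we add to $W$ a direct summand on which $\beta$ vanishes.

If $V$ is a finite-dimensional space of sections of a line bundle, $z(V)$ denotes $z$ of the multiplication map on $V\times V$. We write $t_+=\max(t,0)$.

**Lemma 2.1.** Let $W,B\subset\mathbb C[y_1,y_2]$ be subspaces of dimensions $w,b$, and let $\beta$ be multiplication. Then
$$z(\beta)\le(b-w/2)_++\tfrac14\sqrt w .$$

*Proof.* We first recall the argument for Green's vanishing theorem. An element of $\bigwedge^pW\otimes B$ is a function $F(x_1,\dots,x_p;x)$ of $p+1$ points of $\mathbb C^2$, alternating in the $x_i$. Up to a nonzero factor, $D_\beta$ is the substitution $x_1=x$. So if $D_\beta F=0$, then $F(x_1,\dots,x_p;\cdot)$ vanishes at $x_1,\dots,x_p$.

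Let $B'\subset B$ have dimension $\min(b,p)$. No nonzero element of $B'$ vanishes at $p$ general points, so $D_\beta$ is injective on $\bigwedge^pW\otimes B'$. The kernel in degree $p$ therefore has dimension at most $\binom wp(b-p)_+$.

Let $\xi$ be a binomial random variable with parameters $(w,\frac12)$. It is symmetric about $w/2$, so
$$z(\beta)\le\mathbf E(b-\xi)_+\le(b-w/2)_++\tfrac12\mathbf E|\xi-w/2| .$$
The variance of $\xi$ is $w/4$, which gives the result. ∎

Let $V$ be a space, possibly infinite-dimensional, of holomorphic sections of a line bundle on a connected complex surface. Let $r_n(x)$ be the rank of the jet map $V\to\mathcal O_x/\mathfrak m_x^n$. Put
$$r_n=\max_x r_n(x),\qquad d_i=r_{i+1}-r_i .$$
Then $r_n(x)=r_n$ outside a proper analytic subset. The next lemma is a form of the classical prolongation property of fundamental forms.

**Lemma 2.2.** We have $0\le d_i\le i+1$. If $d_i\le i$, then $d_{i+1}\le d_i$.

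*Proof.* Work on a coordinate ball, with the bundle trivialized, and let $\mathbb F$ be its field of meromorphic functions. The differential operators in $\mathbb F[\partial_1,\partial_2]$ that annihilate $V$ form a left ideal. Their principal symbols span a homogeneous ideal $I\subset\mathbb F[\xi_1,\xi_2]$.

The number $r_n$ is the rank over $\mathbb F$ of the matrix $(\partial^as)_{|a|<n,\,s\in V}$. Hence $d_i=i+1-\dim I_i$. If $I_i\ne0$, then $\dim I_{i+1}\ge\dim(\xi_1I_i+\xi_2I_i)\ge\dim I_i+1$. ∎

**Proposition 2.3.** Suppose $0<N=\dim V<\infty$. Let $\mu$ be the largest vanishing order of a nonzero element of $V$ at a general point. Then
$$z(V)\le\tfrac14\sqrt{2N}\,\bigl(2+\sqrt{\mu+1}\bigr).$$

*Proof.* Choose a point $x$ with $r_n(x)=r_n$ for all $n$, together with local coordinates and a trivialization. Split the filtration by vanishing order as $V=\bigoplus_{i=0}^\mu V_i$. Taking leading terms identifies $V_i$ with a space $B_i$ of homogeneous polynomials of degree $i$, and $\dim B_i=d_i$. Put $B_{\mu+1}=0$.

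*Degeneration.* Let $\beta(v,v')$ be the Taylor polynomial of $vv'$ up to degree $2\mu$. Then $z(V)\le z(\beta)$. Write $\beta=\sum\beta_{ij}^n$, where $\beta_{ij}^n$ is the component from $V_i\times V_j$ to degree $n$. It vanishes unless $n\ge i+j$.

Put $f(i)=(\mu-i)^2$ and $e(n)=f(\lfloor n/2\rfloor)+f(\lceil n/2\rceil)$. For $t\ne0$, the map
$$\beta_t=\sum t^{\,f(i)+f(j)-e(n)}\beta_{ij}^n$$
differs from $\beta$ by linear automorphisms. The function $f$ is strictly convex and strictly decreasing on $[0,\mu]$. Hence, for $i+j\le n\le2\mu$,
$$f(i)+f(j)\ge e(i+j)\ge e(n),$$
with equality throughout exactly when $|i-j|\le1$ and $n=i+j$.

So $\beta_0=\lim_{t\to0}\beta_t$ exists, and $z(\beta)\le z(\beta_0)$. On $B_i\times B_j$, the map $\beta_0$ is multiplication if $|i-j|\le1$, and zero otherwise.

*The degenerate kernel.* Let $\beta^{(i)}$ be the bilinear map on $V\times B_i$ that is multiplication on $(B_i\oplus B_{i+1})\times B_i$ and zero on the other summands.

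Suppose $s=s_0+\dots+s_i\in\ker D_{\beta_0}$, with $s_j\in\bigwedge V\otimes B_j$. The part of $D_{\beta_0}s$ in polynomial degrees $2i$ and $2i+1$ is $D_{\beta^{(i)}}s_i$. Thus $s_i\in\ker D_{\beta^{(i)}}$. Filtering the kernel by the top index $i$ and applying Lemma 2.1, we get
$$z(V)\le\sum_{i=0}^\mu z(\beta^{(i)})\le\frac12\sum_{i=0}^\mu(d_i-d_{i+1})_++\frac14\sum_{i=0}^\mu\sqrt{d_i+d_{i+1}} .$$

By Lemma 2.2, the sequence $(d_i)$ begins $1,2,\dots,k$ and is nonincreasing from then on. So the first sum on the right equals $k$, and $k\le\sqrt{2N}$ because $k(k+1)/2\le N$. By Cauchy–Schwarz, the second sum is at most $\sqrt{2N(\mu+1)}$. ∎

Let $\Pi_m$ be the space of polynomials in $y_1,y_2$ of degree less than $m$. For this space $N=m(m+1)/2$ and $\mu=m-1$. Hence
$$\frac{z(\Pi_m)}{\dim\Pi_m}\longrightarrow0\qquad(m\to\infty).\tag{2.1}$$

## 3. Proofs of Theorems C and B

**Lemma 3.1.** Let $\sigma:S'\to S$ be a composition of blow-ups. Put $A=\sigma^*K$ and $K_{S'}=A+\Delta$. If $L$ is nef and $A-L$ is effective, then
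$$\int_{S'}\frac{e^A}{1+e^L}\,\mathrm{td}(S')\ge\frac{4\chi-K^2}{8}.$$

*Proof.* On a surface, $(1+e^L)^{-1}=\frac12-\frac14L$. Also $\chi(S',A)=\chi$. The integral is therefore
$$\tfrac12\chi-\tfrac14L\cdot\bigl(A-\tfrac12K_{S'}\bigr)=\tfrac12\chi-\tfrac18L\cdot A+\tfrac18L\cdot\Delta .$$
Since $A$ and $L$ are nef, $L\cdot A\le A^2=K^2$ and $L\cdot\Delta\ge0$. ∎

### Proof of Theorem C

Let $V=H^0(S,K)$. Choose $\sigma$ so that the moving part $|L|$ of $|A|$ has no base points. Let $M$ be the kernel of $V\otimes\mathcal O_{S'}\to L$, and put $\mathcal E=\bigwedge M$. Contraction gives an exact sequence
$$0\to\mathcal E\to{\textstyle\bigwedge}V\otimes\mathcal O_{S'}\to\mathcal E\otimes L\to0 .$$
Hence $\mathrm{ch}\,\mathcal E=2^{p_g}/(1+e^L)$. Since $\det M=L^{-1}$, we also have $\mathcal E^\vee\cong\mathcal E\otimes L$.

As $H^0(K_{S'})=V$, the space $H^0(\mathcal E\otimes K_{S'})$ is the kernel of the Koszul differential on $\bigwedge V\otimes V$. Its dimension is $2^{p_g}z(V)$. Both
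$$H^0(\mathcal E\otimes A)\qquad\text{and}\qquad H^2(\mathcal E\otimes A)^*\cong H^0(\mathcal E(L+\Delta))$$
embed in this space. So $\chi(\mathcal E\otimes A)\le2\cdot2^{p_g}z(V)$, and Lemma 3.1 gives
$$4\chi-K^2\le16\,z(V).\tag{3.1}$$
Now apply Proposition 2.3. ∎

### Proof of Theorem B

Suppose the hypotheses hold and $S$ has no fibration of genus at most $g$. Note that $\chi^{1/4}\ge4(g+1)\ge12$. Put
$$\phi(h)=\frac{4(h-1)}h(\chi-h-1)=4\chi-4h-\frac{4(\chi-1)}h .$$
By hypothesis $K^2<\phi(g+1)$. In particular,
$$4\chi-K^2>\frac{4\chi}{g+1}\ge16\chi^{3/4}.\tag{3.2}$$

*Step 1: every fibration has large genus.* Suppose $S$ has a fibration of genus $h$ over a curve of genus $b$. Xiao's slope inequality [X1] states that
$$K^2-8(h-1)(b-1)\ge\frac{4(h-1)}h\bigl(\chi-(h-1)(b-1)\bigr).$$
Since $b\ge0$, it gives $K^2\ge\phi(h)$. Therefore
$$0<\phi(g+1)-\phi(h)=4(h-g-1)\Bigl(1-\frac{\chi-1}{h(g+1)}\Bigr).$$
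As $h\ge g+1$, we get $h>(\chi-1)/(g+1)\ge3\chi^{3/4}$. Hence $2h-2\ge\sqrt{2\chi}\ge\sqrt{K^2/2}$.

*Step 2: a bound for $\mu$.* Ein and Lazarsfeld [EL] proved the following. If $C_t\ni x_t$ is a nontrivial family of pointed integral curves on a smooth projective surface, and $\mathrm{mult}_{x_t}C_t\ge m$, then $C_t^2\ge m(m-1)$.

Pointed curves of given multiplicity form countably many families. So for very general $x\in S$, every integral curve $C\ni x$ moves in a nontrivial family and satisfies $C^2\ge m(m-1)$, where $m=\mathrm{mult}_xC$. We claim that
$$K\cdot C\ge m\sqrt{K^2/2}.$$

If $C^2>0$, then $C^2\ge m^2/2$, and the claim follows from the Hodge index theorem. If $C^2=0$, then $m=1$ and the members of the family are pairwise disjoint. The general member is then a fibre of a fibration, and the claim follows from Step 1.

Sum the claim over the components of a canonical divisor of multiplicity $\mu$ at $x$. Such a divisor exists because $p_g\ge\chi-1>0$. Since $K$ is nef, we get $K^2\ge\mu\sqrt{K^2/2}$. Thus
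$$\mu+1\le\sqrt{8\chi}+1\le3\sqrt\chi .$$

*Step 3: the contradiction.* Noether's inequality and (3.2) give $2p_g\le K^2+4\le4\chi$. By Theorem C,
$$4\chi-K^2\le8\sqrt\chi\,\bigl(2+\sqrt3\,\chi^{1/4}\bigr)<16\chi^{3/4}.$$
This contradicts (3.2) and proves the first assertion.

Finally, take $a_g$ and $b_g$ as stated. If $0<K^2\le a_g\chi-b_g$, then $\chi>b_g/4=256(g+1)^4$ and $K^2<a_g(\chi-g-2)$. So the first assertion applies. ∎

**Sharpness.** Let $S$ be a double cover of $\mathbb P^1\times\mathbb P^1$ branched along a smooth curve of bidegree $(2g+4,2n)$, with $n>2g$. Then
$$K^2=4g(n-2),\qquad\chi=(g+1)(n-1)+1,$$
so $K^2=\frac{4g}{g+1}(\chi-g-2)$. Let $F$ be a fibre of the fibration of genus $g+1$. Then $K-(n-2)F$ is nef. A general member $C$ of a pencil of genus at most $g$ would satisfy $K\cdot C\le2g-2$. This would force $F\cdot C=0$, so $C$ would have genus $g+1$. Hence no such pencil exists.

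## 4. The inequality on an infinite cover

In Sections 4–6, $X\to S$ and $x_0$ are as in Theorem D, and $\Gamma$ is the covering group. All metrics on $X$ are pulled back from $S$.

### Von Neumann dimension

A *$\Gamma$-module* is a unitary representation $H$ of $\Gamma$ that embeds in a countable sum of copies of $\ell^2\Gamma$ and has finite von Neumann dimension.

Let $\mathcal B$ be a von Neumann algebra with a faithful normal tracial state $\tau$ and a trace-preserving action of $\Gamma$. Put $H_{\mathcal B}=H\otimes L^2(\mathcal B)$. Right multiplication by $\mathcal B$ and the diagonal action of $\Gamma$ make this a Hilbert module over the finite von Neumann algebra $\mathcal B\rtimes\Gamma$. Its dimension is $\dim_\Gamma H$.

Morphisms $H_{\mathcal B}\to H'_{\mathcal B}$ are the equivariant bounded operators given by matrices with entries in $\mathcal B$. For $H=\ell^2\Gamma\otimes\mathbb C^n$, the trace $\mathrm{Tr}$ of an endomorphism is $\mathrm{tr}\otimes\tau$ of its diagonal block at $1\in\Gamma$. Submodules are closed by definition.

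Dimension is faithful, additive, and continuous along monotone sequences of submodules. The rank $\mathrm{rk}\,T=\dim\overline{\mathrm{im}\,T}$ satisfies the rank–nullity formula. See [Lü] for these facts. We need three more.

**(D1)** Extending scalars along an equivariant trace-preserving embedding $\mathcal B\to\mathcal B'$ preserves ranks. Indeed, it preserves spectral projections and their traces.

**(D2)** If $T_\lambda\to T$ in norm, then $\liminf\mathrm{rk}\,T_\lambda\ge\mathrm{rk}\,T$. Indeed, $T$ is bounded below on spectral submodules of $T^*T$ of dimension arbitrarily close to $\mathrm{rk}\,T$.

**(D3)** For morphisms $T,T'$, we have $\mathrm{rk}(T+\zeta T')\ge\mathrm{rk}\,T$ for all but countably many $\zeta\in\mathbb C$.

To prove (D3), restrict to $(\ker T)^\perp$, so that $T$ is injective. Suppose $\sum v_i=0$, where $v_i\in\ker(T+\zeta_iT')$ and the $\zeta_i$ are distinct and nonzero. Applying $T'$ and using injectivity gives $\sum\zeta_i^{-1}v_i=0$. By iteration, all $v_i$ vanish. So these kernels are linearly independent, and their dimensions have a finite sum.

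### The Koszul operator

Let $H$ be a separable Hilbert space. The algebra of canonical anticommutation relations [BR, §5.2.2] is generated by elements $c(\ell)$, linear in $\ell\in H^*$, with
$$c(\ell)^2=0,\qquad c(\ell)c(\ell)^*+c(\ell)^*c(\ell)=\|\ell\|^2.\tag{4.1}$$
It has a unique tracial state. Let $\mathcal A_H$ be its von Neumann completion for this trace.

We have $\|c(\ell)\|=\|\ell\|$. An isometry $H^*\to H'^*$ induces a trace-preserving embedding $\mathcal A_H\to\mathcal A_{H'}$. If $H$ is finite-dimensional, then $\mathcal A_H=\mathrm{End}(\bigwedge H)$ with its normalized trace, and $c(\ell)$ is contraction with $\ell$.

From now on, $V$ and $V_2$ are the spaces of $L^2$ holomorphic sections of $K_X$ and $K_X^{\otimes2}$. They are $\Gamma$-modules [At]. Put $v=\dim_\Gamma V$.

By the mean value inequality, $L^2$ holomorphic sections tend to zero at infinity. In particular, $X$ has no nonzero $L^2$ holomorphic functions. Atiyah's $L^2$-index theorem and Serre duality then give $v\ge\chi>0$.

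Put $\mathcal A=\mathcal A_V$, and let $\mathrm{ev}_x\in V^*\otimes K_{X,x}$ be evaluation at $x$. It is holomorphic in $x$. Its norm is $\Gamma$-invariant, hence bounded. So we have a morphism
$$D:V_{\mathcal A}\to(V_2)_{\mathcal A},\qquad(Ds)(x)=c(\mathrm{ev}_x)\,s(x).$$
The following is the analogue of (3.1).

**Proposition 4.1.** $4\chi-K^2\le16\dim\ker D$.

We use the Mishchenko–Fomenko index theorem in the form proved by Schick [Sc]. Let $\mathcal M$ be a von Neumann algebra with a faithful normal tracial state $\tau$. On a closed manifold, twist a Dirac operator by the $L^2$-completion of a smooth bundle $W$ of finitely generated projective $\mathcal M$-modules with connection. Then the kernel and cokernel have finite dimension. The difference of their dimensions is given by the Atiyah–Singer formula, where the Chern character $\mathrm{ch}_\tau W$ is computed from the curvature using $\tau$.

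*Proof.* The base ideal of $V$ is coherent and $\Gamma$-invariant, so it descends to $S$. Choose blow-ups $\sigma:S'\to S$ that make it invertible, and let $X'\to S'$ be the induced cover. In the notation of Lemma 3.1, let $L$ be $A$ minus the base divisor.

Evaluation gives a nowhere vanishing equivariant holomorphic section $\ell$ of $V^*\otimes L$ on $X'$. Locally $\log\|\ell\|^2$ is plurisubharmonic, so $L$ has a semipositive metric and is nef.

Let $\mathcal M=\mathcal A\rtimes\Gamma$, with canonical unitaries $u_\gamma$. Let $\mathcal F=X'\times_\Gamma L^2(\mathcal M)$ be the flat bundle on $S'$ defined by left multiplication by the $u_\gamma$. Left multiplication by $c(\ell)$ is a holomorphic map $\mathcal F\to\mathcal F\otimes L$ of bundles of right $\mathcal M$-modules. Let $\mathcal E$ be its kernel.

By (4.1), $\mathcal E$ is the image of the smooth $\mathcal M$-valued projection $c(\ell)c(\ell)^*/\|\ell\|^2$, and we have a smoothly split exact sequence of holomorphic bundles
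$$0\to\mathcal E\to\mathcal F\to\mathcal E\otimes L\to0 .$$
Since $\mathcal F$ is flat with fibres of dimension one, $\mathrm{ch}_\tau\mathcal E=1/(1+e^L)$.

Let $\mathcal H^i$ be the space of harmonic $(0,i)$-forms with values in $\mathcal E\otimes A$. The index theorem for $\bar\partial+\bar\partial^*$ and Lemma 3.1 give
$$\dim\mathcal H^0+\dim\mathcal H^2\ge\frac{4\chi-K^2}8.\tag{4.2}$$

*The term $\mathcal H^0$.* A holomorphic section of $\mathcal F\otimes K_{S'}$ is an equivariant form $\sum_\gamma s_\gamma u_\gamma$ on $X'$. It is determined by $s_1$, which can be any $L^2$ holomorphic $2$-form with values in $L^2(\mathcal A)$. Such forms on $X'$ and on $X$ are the same. We obtain module isomorphisms
$$H^0(\mathcal F\otimes K_{S'})\cong V_{\mathcal A},\qquad H^0(\mathcal E\otimes K_{S'})\cong\ker D .$$
Since $K_{S'}-A$ is effective, $\dim\mathcal H^0\le\dim\ker D$.

*The term $\mathcal H^2$.* The relations (4.1) are unchanged when products are reversed. So $\mathcal M$ has a trace-preserving linear anti-automorphism $a\mapsto a^t$ that fixes all the generators of $\mathcal A$ and their adjoints, and sends $u_\gamma$ to $u_\gamma^{-1}$.

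The form $\tau(a^tb)$ is a flat perfect bilinear pairing on $\mathcal F$, for which $c(\ell)$ is symmetric. In each fibre the kernel and image of $c(\ell)$ coincide, so $\mathcal E$ is its own annihilator. Hence
$$\mathcal E^\vee\cong\mathcal F/\mathcal E\cong\mathcal E\otimes L .$$
The module structures correspond under $t$, so this identification preserves dimensions.

The Hodge star identifies $\mathcal H^2$, conjugate-linearly, with $H^0(\mathcal E^\vee(\Delta))\cong H^0(\mathcal E(L+\Delta))$. This embeds in $H^0(\mathcal E\otimes K_{S'})$. Thus $\dim\mathcal H^2\le\dim\ker D$, and (4.2) finishes the proof. ∎

It remains to prove that $\ker D=0$. We first show that $V$ is almost exactly described by its jets along a suitable invariant random set of points. We then degenerate $V$ to copies of $\Pi_m$ placed at those points and use (2.1).

## 5. Interpolation on a random set of points

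Normalize $dd^c$ so that $dd^c\log|f|^2$ is the divisor of $f$. Write $\nu(T,x)$ for the Lelong number of a current $T$ at $x$.

By Hörmander's $L^2$-estimates [De, Ch. VIII], there is an ample Hermitian line bundle on $S$ whose space $\Lambda$ of $L^2$ holomorphic sections on $X$ has no base points. Fix a Kähler form $\theta$ on $S$ that dominates the Chern forms of this bundle and of $K$.

The next lemma is the only place where the hypothesis on $x_0$ is used. It is in the spirit of [Kol] and [Ta].

**Lemma 5.1.** For each $k\ge1$ there is a compact set $Y\subset X$ such that every closed positive $(1,1)$-current $T$ on $X$ satisfies
$$\int_YT\wedge\theta\ge k\,\nu(T,x_0).$$

*Proof.* Let $\Lambda_k\subset\Lambda$ consist of the sections vanishing to order at least $k$ at $x_0$. Let $t_1,\dots,t_n$ be an orthonormal basis of its finite-dimensional orthogonal complement.

The Bergman function of $\Lambda$ is the sum of the pointwise squared norms of an orthonormal basis. It is continuous, positive and $\Gamma$-invariant, so it is bounded below by a positive constant. On the base locus of $\Lambda_k$ it equals $\sum|t_i|^2$, which tends to zero at infinity. So this base locus is a compact analytic set. By the hypothesis on $x_0$, the point $x_0$ is isolated in it.

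Choose finitely many $s_j\in\Lambda_k$ whose only common zero in a small closed ball around $x_0$ is $x_0$. Rescale them so that $\psi_0=\log\sum|s_j|^2$ is positive on the boundary of the ball. Put $\psi=\psi_0$ in the ball and $\psi=\max(\psi_0,0)$ outside it. Then $\theta+dd^c\psi\ge0$, the function $\psi$ has compact support, and its only pole is at $x_0$, with Lelong number at least $k$.

By [De, Ch. III, §§4 and 7], $T\wedge(\theta+dd^c\psi)$ is a well-defined positive measure, with mass at least $k\,\nu(T,x_0)$ at $x_0$. Let $Y$ be a compact neighbourhood of the support of $\psi$. The compactly supported current $dd^c(\psi T)$ has integral zero, so this measure has mass $\int_YT\wedge\theta$ on $Y$. ∎

Let $\Omega=[0,1]^\Gamma$, with the product probability measure. Write $|U|$ for the measure of $U\subset\Omega$ and $\mathbf E$ for expectation. The shift action of $\Gamma$ is ergodic and essentially free. Freeness implies:

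**(F)** If $F\subset\Gamma\setminus\{1\}$ is finite, then every set of positive measure contains a set $U$ of positive measure with $\gamma U\cap U=\emptyset$ for all $\gamma\in F$.

Write $H_\Omega$ for $H_{L^\infty(\Omega)}$. Its submodules are the measurable equivariant families of closed subspaces of $H$. Morphisms are uniformly bounded measurable equivariant families of operators.

At each $x\in X$, fix local coordinates and a trivialization of $K_X$. Give $\Pi_n$ the inner product for which the monomials are orthonormal. For $s\in V$, let $j^n_{x,\gamma}s\in\Pi_n$ be the Taylor polynomial of $\gamma^{-1}s$ at $x$. This is the jet of $s$ at $\gamma x$.

A *mark* is a pair $(x,U)$, where $x\in X$ and $U\subset\Omega$ has positive measure. Given marks $(x_1,U_1),\dots,(x_l,U_l)$, put
$$I=\{1,\dots,l\}\times\Gamma,\qquad Z_\omega=\{(i,\gamma)\in I:\gamma^{-1}\omega\in U_i\}.$$
The spaces $\ell^2(Z_\omega)$ form a submodule $\ell^2Z\subset(\ell^2I)_\Omega$, of dimension $|Z|:=\sum|U_i|$. By Cauchy's estimates, taking jets defines a morphism
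$$J^n:V_\Omega\to\ell^2Z\otimes\Pi_n,\qquad J^n_\omega s=(j^n_{x_i,\gamma}s)_{(i,\gamma)\in Z_\omega}.$$

Fix $m\ge1$ and put $r=\dim\Pi_m$.

**Lemma 5.2.** Let $V'\subset V_\Omega$ be a nonzero submodule. There is $x\in X$ such that $j^m_{x,1}:V'_\omega\to\Pi_m$ is surjective for $\omega$ in a set of positive measure.

*Proof.* Suppose not. Surjectivity on jets is an open condition on $x$. Using a countable dense set of points, we see that almost every $V'_\omega$ fails to be surjective at every point. By Lemma 2.2, all its numbers $d_i$ are less than $m$. Hence, for every $n$, its jets of degree less than $n$ at any point span a space of dimension at most $mn$.

Let $d=\dim V'>0$. Fix $k$, and take $Y$ from Lemma 5.1. Let $F$ be the finite set of $\gamma\ne1$ with $\gamma Y\cap Y\ne\emptyset$. By (F), for large $n$ there is a set $U$ with $|U|=d/(2mn)$ and $\gamma U\cap U=\emptyset$ for all $\gamma\in F$.

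For the single mark $(x_0,U)$, the rank of $J^n$ on $V'$ is at most $mn|U|=d/2$. Its kernel $V''\subset V'$ is therefore nonzero. By ergodicity, $V''_\omega\ne0$ almost surely.

Let $\varphi_\omega$ be the logarithm of the Bergman function of $V''_\omega$. These functions are uniformly bounded above. The currents $T_\omega=\theta+dd^c\varphi_\omega$ are closed and positive, and $T_{\gamma\omega}=\gamma_*T_\omega$. For $\omega\in U$ we have $\nu(T_\omega,x_0)\ge n$.

Choose a smooth compactly supported function $\rho\ge0$ on $X$ with $\sum_\gamma\rho\circ\gamma=1$. We claim that
$$\mathbf E\int_X\rho\,T_\omega\wedge\theta\le\int_S\theta^2.\tag{5.1}$$
Put $\varphi_{\omega,j}=\max(\varphi_\omega,-j)$. The function $\mathbf E\varphi_{\omega,j}$ is bounded and $\Gamma$-invariant, so its integral against $dd^c\rho\wedge\theta$ is zero. Thus
$$\mathbf E\int_X\rho\,(\theta+dd^c\varphi_{\omega,j})\wedge\theta=\int_S\theta^2 .$$
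The currents $\theta+dd^c\varphi_{\omega,j}$ are positive and converge weakly to $T_\omega$. Fatou's lemma gives (5.1).

For each $\omega$, the sets $\gamma Y$ with $\gamma^{-1}\omega\in U$ are pairwise disjoint. By (5.1), equivariance and Lemma 5.1,
$$\int_S\theta^2\ge\sum_\gamma\mathbf E\Bigl[1_U(\gamma^{-1}\omega)\int_{\gamma Y}\rho\,T_\omega\wedge\theta\Bigr]=\mathbf E\Bigl[1_U(\omega)\int_YT_\omega\wedge\theta\Bigr]\ge|U|\,kn=\frac{kd}{2m}.$$
This is false for large $k$. ∎

The next lemma is a Rokhlin-type paving argument; compare [Po].

**Lemma 5.3.** Let $V'\subset V_\Omega$ be a nonzero submodule, and let $\epsilon>0$. There is a mark $(x,U)$ for which $J^m|_{V'}$ has rank at least $(r-\epsilon)|U|$.

*Proof.* Take $x$ from Lemma 5.2. Let $j_\omega:V'_\omega\to\ell^2\Gamma\otimes\Pi_m$ be the jet map along the whole orbit of $x$. Write $G_\omega=j_\omega j_\omega^*$ as a matrix of $r\times r$ blocks $G_\omega(\gamma,\gamma')$.

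The block $G_\omega(1,1)$ is positive definite on a set of positive measure, and the columns of $G_\omega$ are square-summable. So there are $\kappa>0$, a finite set $F\subset\Gamma\setminus\{1\}$, and a set of positive measure on which
$$G_\omega(1,1)\ge\kappa,\qquad\sum_{\gamma\notin F\cup\{1\}}\|G_\omega(\gamma,1)\|_{\mathrm{HS}}^2\le\epsilon\kappa^2 .$$
Choose $U$ inside this set by (F).

For the mark $(x,U)$, the operator $(J^m|_{V'})(J^m|_{V'})^*$ is the compression of $G$ to $\ell^2Z\otimes\Pi_m$. Write it as $G_0+G_1$, where $G_0$ is its block diagonal part. Then $G_0\ge\kappa$ and $\mathrm{Tr}(G_1^*G_1)\le\epsilon\kappa^2|U|$.

On the kernel of $G_0+G_1$ we have $\|G_1f\|\ge\kappa\|f\|$. So this kernel has dimension at most $\epsilon|U|$. ∎

**Proposition 5.4.** For every $\eta>0$ there is a finite family of marks such that the kernel of $J^m:V_\Omega\to\ell^2Z\otimes\Pi_m$ and the orthogonal complement of its image both have dimension at most $\eta$.

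*Proof.* Let $0<\epsilon\le\frac12$. For a set $\Sigma$ of marks, let $V(\Sigma)\subset V_\Omega$ be the intersection of the kernels of their maps $J^m$. Consider the sets $\Sigma$ satisfying
$$\dim V(\Sigma)+(r-\epsilon)\sum_{(x,U)\in\Sigma}|U|\le v .$$
The empty set qualifies, and the condition passes to unions of chains. By Zorn's lemma there is a maximal such $\Sigma$. It is countable, since the sum is finite. Also $V(\Sigma)=0$, since otherwise Lemma 5.3 would let us add a mark.

By continuity of dimension, some finite subfamily has $\dim\ker J^m\le\epsilon$. For this subfamily $(r-\epsilon)|Z|\le v$, and in particular $|Z|\le2v$. The orthogonal complement of the image has dimension
$$r|Z|-v+\dim\ker J^m\le\epsilon|Z|+\epsilon\le\epsilon(2v+1).$$
Take $\epsilon$ small. ∎

## 6. Proof of Theorem D

In finite dimension we used the invariance of $z$ under linear changes of coordinates. The algebra $\mathcal A_H$ is functorial only for isometries, so we need a substitute.

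Let $H$ be a $\Gamma$-module and $\alpha:H_\Omega\to V_\Omega$ a morphism. Put $\mathcal B=L^\infty(\Omega)\,\bar\otimes\,\mathcal A_H$ and define
$$D_\alpha:V_{\mathcal B}\to(V_2)_{\mathcal B},\qquad(D_\alpha s)(\omega,x)=c(\mathrm{ev}_x\circ\alpha_\omega)\,s(\omega,x).$$
This depends linearly on $\alpha$.

**Lemma 6.1.** $\mathrm{rk}\,D_\alpha\le\mathrm{rk}\,D$.

*Proof.* After scaling, assume $\|\alpha\|\le1$. For $\zeta\in\mathbb C$, put
$$\alpha_\zeta=\bigl(\alpha,\ \zeta(1-\alpha\alpha^*)^{1/2}\bigr):(H\oplus V)_\Omega\to V_\Omega .$$
If $|\zeta|=1$, then $\alpha_\zeta\alpha_\zeta^*=1$. So $\ell\mapsto\ell\circ\alpha_{\zeta,\omega}$ is an isometry $V^*\to(H\oplus V)^*$ for almost every $\omega$. These isometries define an equivariant trace-preserving embedding
$$\mathcal A_V\to L^\infty(\Omega)\,\bar\otimes\,\mathcal A_{H\oplus V}$$
that takes $D$ to $D_{\alpha_\zeta}$. By (D1), $\mathrm{rk}\,D_{\alpha_\zeta}=\mathrm{rk}\,D$ on the whole unit circle.

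Since $D_{\alpha_\zeta}$ is an affine function of $\zeta$, (D3) gives $\mathrm{rk}\,D_{\alpha_0}\le\mathrm{rk}\,D$. Finally, $\mathrm{rk}\,D_{\alpha_0}=\mathrm{rk}\,D_\alpha$ by (D1). ∎

**Proposition 6.2.** $\ker D=0$.

*Proof.* Fix $m\ge1$ and $\eta>0$, and choose marks as in Proposition 5.4. Put $H=\ell^2I\otimes\Pi_m$ and $\mathcal B=L^\infty(\Omega)\,\bar\otimes\,\mathcal A_H$.

*Step 1: an approximate inverse of $J^m$.* Let $E\subset\ell^2Z\otimes\Pi_m$ be the spectral submodule of $J^m(J^m)^*$ for an interval $[\epsilon,\infty)$. For small $\epsilon>0$, it has codimension at most $2\eta$. The map $J^m$ has a bounded right inverse on $E$.

Put
$$Q=\{f\in\ell^2Z:\ f\otimes y^a\in E\text{ for all }|a|<m\}.$$
This submodule has codimension at most $2r\eta$ in $\ell^2Z$. Let $q$ be the orthogonal projection of $(\ell^2I)_\Omega$ onto $Q$. Composing $q\otimes1$ with the right inverse gives a morphism
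$$R:H_\Omega\to V_\Omega,\qquad J^mR=q\otimes1 .$$

*Step 2: rescaling.* For $\lambda>0$, let $\delta_\lambda$ be the substitution $y\mapsto\lambda y$ on polynomials. Put
$$R_\lambda=R\,\delta_\lambda^{-1},\qquad w_\lambda=\delta_\lambda J^{2m}R_\lambda:H_\Omega\to\ell^2Z\otimes\Pi_{2m}.$$
The part of $w_\lambda$ with values in degrees less than $m$ is $q\otimes1$. Every other component goes from a degree less than $m$ to a degree at least $m$, so it is $O(\lambda)$. Hence, as $\lambda\to0$,
$$w_\lambda\to w_0:=q\otimes\iota$$
in norm, where $\iota:\Pi_m\to\Pi_{2m}$ is the inclusion.

*Step 3: degenerating $D$.* Let $w:H_\Omega\to\ell^2Z\otimes\Pi_{2m}$ be any morphism. For $p\in Z_\omega$, let $w_{p,a}\in H^*$ be the coefficient of $y^a$ at $p$ in $w_\omega$. Extend all scalars to $\mathcal B$, and define an endomorphism $C_w$ of $\ell^2Z\otimes\Pi_{2m}$ by
$$(C_wf)_p=\sum_{|a|<2m}c(w_{p,a})\,y^af_p\pmod{(y_1,y_2)^{2m}} .$$
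It is linear in $w$, and $\|C_w\|\le(\dim\Pi_{2m})\|w\|$.

Define $J^{2m}$ on $V_2$ using the induced trivializations. The Taylor series of a product is the product of the Taylor series, so
$$\delta_\lambda\,J^{2m}\,D_{R_\lambda}\,R_\lambda=C_{w_\lambda}w_\lambda .$$
By Lemma 6.1, the left side has rank at most $\mathrm{rk}\,D$. Letting $\lambda\to0$ and using (D2), we obtain
$$\mathrm{rk}\,D\ge\mathrm{rk}(C_{w_0}w_0).\tag{6.1}$$

*Step 4: the rank of the limit.* Restrict $C_{w_0}$ to $\ell^2Z\otimes\Pi_m$. It is block diagonal, with one block for each $p\in Z_\omega$. Let $e_p\in\ell^2I$ be the corresponding basis vector. The functionals $(w_0)_{p,a}$ with $|a|<m$ are mutually orthogonal, and each has norm $\|q_\omega e_p\|$. Those with $|a|\ge m$ vanish.

Suppose $q_\omega e_p\ne0$. After normalization, these functionals define an isometry $\Pi_m^*\to H^*$, and hence a trace-preserving embedding $\mathrm{End}(\bigwedge\Pi_m)\to\mathcal A_H$. Up to a nonzero scalar, this embedding takes the Koszul differential of $\Pi_m$ to the block at $p$. So the projection onto the kernel of that block has trace $z(\Pi_m)$.

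The vectors $e_p$ with $p\in Z_\omega$ and $q_\omega e_p=0$ span a submodule of $\ell^2Z$ orthogonal to $Q$. It has dimension at most $2r\eta$, so these blocks contribute at most $2r^2\eta$ to the kernel.

Thus the kernel of $C_{w_0}$ on $\ell^2Z\otimes\Pi_m$ has dimension at most $z(\Pi_m)|Z|+2r^2\eta$. The image $Q\otimes\Pi_m$ of $w_0$ has dimension at least $r|Z|-2r^2\eta$. Also $r|Z|\ge\mathrm{rk}\,J^m\ge v-\eta$. So (6.1) gives
$$\mathrm{rk}\,D\ge\bigl(r-z(\Pi_m)\bigr)|Z|-4r^2\eta\ge\Bigl(1-\frac{z(\Pi_m)}r\Bigr)(v-\eta)-4r^2\eta .$$

First let $\eta\to0$ with $m$ fixed. Then let $m\to\infty$ and use (2.1). We get $\mathrm{rk}\,D\ge v$, so $\ker D=0$. ∎

Propositions 4.1 and 6.2 together prove Theorem D. ∎

## 7. Proof of Theorem A

Suppose $K^2<4\chi$ and $\pi_1(S)$ is infinite.

By Campana [Ca] and Kollár [Kol], there is a dominant almost holomorphic map $S\dashrightarrow\mathrm{Sh}(S)$, with connected fibres, that has the following property. An irreducible subvariety through a very general point lies in a fibre if and only if the fundamental group of its normalization has finite image in $\pi_1(S)$.

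Since $\pi_1(S)$ is infinite, $\mathrm{Sh}(S)$ is not a point.

Suppose $\mathrm{Sh}(S)$ is a surface. A compact irreducible curve in the universal cover projects to a curve whose normalization has fundamental group with finite image in $\pi_1(S)$. So a point above a very general point of $S$ lies on no compact curve. Theorem D then gives $K^2\ge4\chi$, a contradiction.

Hence $\mathrm{Sh}(S)$ is a curve. An almost holomorphic map from a smooth surface to a smooth projective curve is a morphism. We therefore have a fibration $f$, with general fibre $F$, such that the image $G$ of $\pi_1(F)$ in $\pi_1(S)$ is finite. There is a standard exact sequence (see [MP, §1])
$$1\to G\to\pi_1(S)\to\pi_1^{\mathrm{orb}}(f)\to1 .$$
Here $\pi_1^{\mathrm{orb}}(f)$ is the fundamental group of the base, with the orbifold structure given by the multiple fibres. This group is infinite, so it has a subgroup of finite index that is the fundamental group of a curve of positive genus.

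Take the preimage of this subgroup in $\pi_1(S)$ and intersect it with the centralizer of $G$. The result has finite index in $\pi_1(S)$. It is a central extension of $\pi_1(C')$ by the centre $G_0$ of $G$, for some curve $C'$ of positive genus. The extension class lies in $H^2(C',G_0)\cong G_0$. It vanishes on any connected étale cover $C\to C'$ of degree $|G_0|$. So the extension splits over $\pi_1(C)$, and $\pi_1(C)$ embeds in $\pi_1(S)$ with finite index. ∎

**Sharpness.** A double cover of an abelian surface branched along a smooth ample curve has $K^2=4\chi$ and fundamental group $\mathbb Z^4$.

**Corollary.** Let $G$ be the fundamental group of a smooth projective surface. Suppose $G$ is infinite and no subgroup of finite index is the fundamental group of a curve. Then the closure of the set of slopes $c_1^2/c_2$ of minimal surfaces of general type with fundamental group $G$ is exactly $[\frac12,3]$.

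*Proof.* The slopes are dense in $[\frac12,3]$ by Troncoso–Urzúa [TU] and Falla Luza [FL]. They are at most $3$ by the Bogomolov–Miyaoka–Yau inequality. They are at least $\frac12$ by Theorem A and Noether's formula. ∎
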